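\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tr}{\operatorname{tr}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\title{Ramanujan towers with prescribed circuits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
Let $q\ge2$. We prove that an infinite connected $(q+1)$-regular graph with finitely many circuits is the minimal common covering of a tower of non-bipartite Ramanujan graphs if and only if its spectral radius is $2\sqrt q$. We also determine which finite graphs can be contained in all members of such a tower.
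\end{abstract}
\maketitle

\section{Introduction}

Fix an integer $q\ge2$ and put $d=q+1$, $\rho=2\sqrt q$. A finite connected $d$-regular graph is \emph{Ramanujan} if its adjacency eigenvalues other than $\pm d$ lie in $[-\rho,\rho]$. An infinite connected $d$-regular graph $Y$ is \emph{Ramanujan} if its adjacency operator satisfies $\|A_Y\|\le\rho$. Large finite Ramanujan graphs have three main sources:
\begin{itemize}
\item Number theory, when $q$ is a prime power \cite{LPS,Mar,Mor}. See \cite{KPV} for recent non-bipartite towers of this kind.
\item Interlacing polynomials, which give Ramanujan coverings of bipartite Ramanujan graphs in every degree \cite{MSS,HPS}.
\item Resolvent estimates, which give non-bipartite graphs in every degree, at random \cite{HMY} or deterministically \cite{OAI}, without covering maps between them.
\end{itemize}

Short circuits are rare in a large Ramanujan graph \cite{AGV}, but they do occur. Glasner \cite{Gl} constructed arithmetic towers of Ramanujan graphs of girth $1$ whose minimal common covering is the tree. He also observed that the minimal common covering of a tower of Lubotzky--Phillips--Sarnak graphs has at most one circuit, and asked whether other Ramanujan towers can have more. In positive characteristic there are non-Abelian subgroups defined over subfields, and Kamber and Kaufman \cite{KK} used them to find certain extremal subgraphs in arithmetic Ramanujan graphs. Other subgraphs have been planted at the cost of an error $o(1)$ in the eigenvalue bound \cite{Ka,MM}.

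We determine, in every degree, which finite subgraphs and which common coverings with finitely many circuits are possible.

\begin{definition}
A \emph{tower} is a sequence of coverings $\cdots\to X_2\to X_1$ of finite connected graphs, with $|VX_j|\to\infty$ and with compatible base vertices $o_j$. Its \emph{minimal common covering} is the covering of $X_1$ that corresponds to $\bigcap_j\pi_1(X_j,o_j)$.

A finite graph $F$ with degrees at most $d$ is \emph{admissible} if the matrix
\[
\Delta_F=\rho I-A_F-q^{-1/2}D_F,\qquad D_F=\operatorname{diag}(d-\deg x),
\]
is positive semidefinite.
\end{definition}

Below, $c_0>0$ is an absolute constant.

\begin{theorem}\label{thm:main}
Let $Y$ be an infinite connected $d$-regular graph with finitely generated fundamental group. Let $F$ be a finite graph, possibly empty, with degrees at most $d$. The following are equivalent:
\begin{enumerate}
\item There is a tower of Ramanujan graphs $X_j$, all containing $F$, whose minimal common covering is $Y$.
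\item $Y$ is Ramanujan and $F$ is admissible.
\end{enumerate}
In this case the $X_j$ can be chosen non-bipartite, with all circuits of length at most $c_0\log_d|VX_j|$ lying in a subgraph that is the disjoint union of $F$ and a ball of $Y$.
\end{theorem}

The theorem is false without finite generation; see Section \ref{sec:remarks}. The successive coverings in the tower are provided by the next statement.

\begin{theorem}\label{thm:cover}
Let $X$ be a finite connected $d$-regular graph and let $N\ge N_0(X)$. Let $F$ be an admissible graph with at most $N^{c_0}$ vertices. Then every immersion $F\to X$ extends to an $N$-sheeted covering $X'\to X$, with $F\subset X'$, such that:
\begin{enumerate}
\item All new eigenvalues of $X'$ lie in $(-\rho,\rho)$.
\item All circuits of $X'$ of length at most $2c_0\log_dN$ lie in $F$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
In every degree $d\ge3$:
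\begin{enumerate}
\item For each $g\ge1$ there is a tower of non-bipartite Ramanujan graphs of girth exactly $g$ whose minimal common covering is the tree.
\item Every free group of finite or countable rank is the fundamental group of the minimal common covering of a tower of non-bipartite Ramanujan graphs.
\item An infinite connected $d$-regular rooted graph is a rooted limit of finite non-bipartite Ramanujan graphs if and only if it is Ramanujan.
\end{enumerate}
\end{corollary}

Part (1) contains Glasner's theorem, and part (2) answers his question.

We build the covering at random, a few edges at a time, keeping one positive definite quadratic form for each end of the spectrum. Working at the exact Ramanujan bound makes a certain trace slightly too large at the start. We cancel the excess by biasing the choices during one short period. The effect of the bias is governed by third moments, which can be computed from the non-backtracking walk on $X$. We end with a partial covering whose few unused half-edges behave slightly better than the roots of infinite trees. This margin lets us attach $F$ even when $\Delta_F$ is singular.

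\medskip
\noindent\textbf{Remark:} The forms \eqref{eq:P} and their update (Lemma \ref{lem:update}) are versions for coverings of those in \cite{OAI}. That paper also controls entries by high moments, and it uses a bias, in a final round of switchings, to reach the exact bound. We use none of its estimates. The threshold expressed by admissibility is also known: it appears in Friedman's theory of tangles \cite{Fr} and in the criterion for infinite Ramanujan graphs in \cite{AGV}.

\section{Review}

\subsection{Coverings}
A graph $X$ has vertices $VX$ and directed edges $EX$. An edge $e$ has an origin $oe$ and an inverse $\bar e\ne e$. Loops and multiple edges are allowed, and a loop contributes $2$ to the degree and to the adjacency matrix. Subgraphs need not be induced or connected. A morphism is an \emph{immersion} if it is injective on the edges leaving each vertex. The \emph{new} eigenvalues of a finite covering are those on the functions with sum zero on every fibre. The other eigenvalues are those of the base.

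If $X$ is finite, connected and $d$-regular with $d\ge3$, the non-backtracking walk on $EX$ is irreducible \cite{KS}. If $X$ has an odd circuit, this walk has odd period, so $-1$ is not one of its eigenvalues.

\subsection{Admissible graphs}
A vertex $x$ of $F$ has $d-\deg x$ missing half-edges, called \emph{stubs}. Let $F^*$ be the $d$-regular graph obtained by hanging an infinite tree on each stub. For finitely supported $f$,
\begin{equation}\label{eq:tree}
\langle f,(\rho-A_{F^*})f\rangle=\langle f|_F,\Delta_Ff|_F\rangle+\sum_{x\to y}\bigl(q^{-1/4}f(x)-q^{1/4}f(y)\bigr)^2,
\end{equation}
where the sum is over the added edges, directed away from $F$.

\begin{lemma}\label{lem:adm}\
\begin{enumerate}
\item $F$ is admissible if and only if $\|A_{F^*}\|\le\rho$.
\item Finite subgraphs of infinite Ramanujan graphs are admissible.
\item A connected graph that covers arbitrarily large finite Ramanujan graphs is Ramanujan. A finite graph contained in arbitrarily large finite Ramanujan graphs is admissible.
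\item If $F$ is admissible, then $\rho^2-\|A_F\|^2\ge(d-\rho)^2/(d|VF|)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) One direction is clear from \eqref{eq:tree}. For the other, extend a function on $F$ by the value $q^{-j/2}(1-j/R)_+f(x)$ at depth $j$ below $x$. The sum in \eqref{eq:tree} is then $O(1/R)$.

(2), (3) An inclusion of $F$ in a $d$-regular graph extends to a covering map on each component of $F^*$. Covering maps are injective on closed walks from a given vertex, and $\|A\|=\lim_jA^{2j}(o,o)^{1/2j}$ on a connected graph. For (3), note that $A_X^{2j}(o,o)\le\rho^{2j}+2d^{2j}/|VX|$ when $X$ is Ramanujan.

(4) Let $f\ge0$ be a unit eigenvector of $A_F$ with eigenvalue $\|A_F\|$. Then $A_{F^*}f=\|A_F\|f+w$, with $w$ supported on at most $d|VF|$ vertices outside $F$. Summing coordinates gives $\sum w\ge d-\rho$. Now use $\|A_F\|^2+|w|^2\le\rho^2$.
\end{proof}

\section{Ramanujan graphs with prescribed circuits}

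Fix a finite connected $d$-regular graph $X$ and put $E=EX$. Let $\Sigma=\{1\}$ if $X$ is bipartite and $\Sigma=\{1,-1\}$ otherwise. On the vertex set $VX\times[n]$, give $(oe,i)$ a stub $(e,i)$ of \emph{type} $e$, for every $e\in E$. Joining a stub of type $e$ to one of type $\bar e$ creates an edge over $e$. Let $\cN$ be the space of real functions on $VX\times[n]$ with sum zero on every fibre. We write $f(c)$ for the value of $f$ at the vertex of a stub $c$.

Mark $s$ stubs of each type, all at distinct vertices, and call them \emph{ports}. Let $H$ be any graph with degrees at most $d$, possibly with additional vertices, that uses the ports and no other stubs of $VX\times[n]$. Put
\[
\alpha=10^{-4},\qquad\delta=n^{-1/3+12\alpha}.
\]

\begin{proposition}\label{prop}
There is an absolute constant $0<\kappa<\alpha$ with the following property. If $n\ge n_0(X)$ and $1\le s\le n^\kappa$, the stubs other than the ports can be joined, respecting types, into a graph $G$ such that:
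\begin{enumerate}
\item For $\sigma\in\Sigma$ and $f\in\cN$,
\[
\langle f,(\rho-\sigma A_G)f\rangle\ge\delta^2|f|^2+\sqrt q\,(1+\delta/3)\sum_{c\text{ port}}f(c)^2 .
\]
\item No circuit of $G\cup H$ of length at most $\kappa\log_dn$ has an edge in $G$.
\end{enumerate}
\end{proposition}

We prove this in Section \ref{sec:construction}. First we deduce the theorems.

\begin{lemma}\label{lem:glue}
Let $F$ be admissible with $|VF|\le s|E|$. Let $H$ consist of $F$, edges from the stubs of $F$ to distinct ports, and a matching of the remaining ports. Types need not be respected in $H$. Put $X'=G\cup H$. For large $n$ and $\sigma\in\Sigma$, the matrix $\sigma A_{X'}$ has no more eigenvalues in $[\rho,\infty)$ than $\sigma A_X$.
\end{lemma}

\begin{proof}
Put $\gamma=\sqrt q(1+\delta/3)$ and let $f=(f_1,f_2)\in\cN\oplus\R^{VF}$. On an edge from a port $c$ to $x\in VF$ use $2|f(c)f(x)|\le\gamma f(c)^2+\gamma^{-1}f(x)^2$. On an edge between ports use $2|f(c)f(c')|\le\gamma f(c)^2+\gamma f(c')^2$. With $f_2^+(x)=|f_2(x)|$ this gives
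\[
\langle f,(\rho-\sigma A_{X'})f\rangle\ge\delta^2|f_1|^2+\Bigl\langle f_2^+,\frac{\Delta_F+(\delta/3)(\rho-A_F)}{1+\delta/3}f_2^+\Bigr\rangle\ge\delta^2|f|^2,
\]
by Lemma \ref{lem:adm}(4) and $s\delta\to0$.

Let $\bar u$ lie in the span of the eigenvectors of $\sigma A_X$ with eigenvalue less than $\rho$. Let $u$ be its lift to $VX\times[n]$, extended by zero on $F$. Then $A_{X'}u$ differs from the lift of $A_X\bar u$ at only $O(s)$ vertices, by a vector of norm $O(\sqrt{s/n}\,|u|)$. Lifts are orthogonal to $f$. So for some $a=a(X)>0$,
\[
\langle f+u,(\rho-\sigma A_{X'})(f+u)\rangle\ge\delta^2|f|^2+a|u|^2-O(\sqrt{s/n})\,|f||u| .
\]
This is positive definite because $s/n=o(\delta^2)$. The codimension of the space of all $f+u$ is the number of eigenvalues of $\sigma A_X$ in $[\rho,\infty)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cover}]
Take $c_0=\kappa/3$, $s=\lfloor N^{c_0}\rfloor$ and $n=N-s$. Add isolated vertices to $F$ until it has $s$ vertices over each vertex of $X$. It remains admissible. The immersion gives types to its stubs, and the types $e$ and $\bar e$ occur equally often, at most $s$ times. So $H$ can be chosen to respect types, and then $X'$ is an $N$-sheeted covering. By Lemma \ref{lem:glue}, the old eigenvalues account for all eigenvalues of $\sigma A_{X'}$ in $[\rho,\infty)$. This proves (1), since for bipartite $X$ the new spectrum is symmetric. Part (2) holds because all circuits of $H$ lie in $F$.
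\end{proof}

\begin{lemma}\label{lem:first}
Every admissible $F$ lies in arbitrarily large non-bipartite Ramanujan graphs $X'$ whose circuits of length at most $c_0\log_d|VX'|$ all lie in $F$.
\end{lemma}

\begin{proof}
Add an isolated vertex if necessary, to make the number of stubs of $F$ even. Apply Lemma \ref{lem:glue} with $X=K_{d+1}$, whose eigenvalues are $d$ and $-1$. Then $X'$ has one eigenvalue in $[\rho,\infty)$ and none in $(-\infty,-\rho]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Lemma \ref{lem:adm}(3) shows that (1) implies (2). Assume (2). Let $F_1\subset F_2\subset\cdots$ be induced balls around a vertex $o$ that exhaust $Y$, with all circuits of $Y$ in $F_1$. Then $F_j^*=Y$, and $F\sqcup F_j$ is admissible. Lemma \ref{lem:first} gives $X_1\supset F\sqcup F_1$, and the inclusion of $F_1$ extends to a covering $Y\to X_1$.

Given $X_j\supset F$ and a covering $Y\to X_j$, apply Theorem \ref{thm:cover} to the immersion $F\sqcup F_{j+1}\to X_j$, with $N\ge|VX_j|$ large. We get a non-bipartite Ramanujan graph $X_{j+1}\supset F\sqcup F_{j+1}$ with the required short circuits. Since $F_{j+1}$ carries $\pi_1(Y,o)$, its inclusion extends to a lift $Y\to X_{j+1}$ of $Y\to X_j$.

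Let $o_j$ be the image of $o$. Clearly $\pi_1(Y,o)\subset\bigcap_j\pi_1(X_j,o_j)$. Conversely, a path from $o$ in $Y$ that closes up in every $X_j$ is closed, because its ends lie in some $F_j$, and $F_j$ embeds in $X_j$.
\end{proof}

\section{Construction of the partial covering}\label{sec:construction}

We now prove Proposition \ref{prop}. Throughout, $n$ is large, and constants in $O(\cdot)$ may depend on $X$ and $\kappa$. We write $x\lesssim y$ or $x=\tO(y)$ if $|x|\le n^{C\kappa}y$ with an \emph{absolute} constant $C$. Only finitely many such $C$ occur. We take $\kappa=1/p$, where $p$ is an even integer so large that $10\kappa$ and all the numbers $C\kappa$ are less than $\alpha/10$. Schatten norms are denoted by $\|\cdot\|_j$.

\subsection{The quadratic forms}
A stub is \emph{free} if it is not a port and has not been joined. At \emph{time} $k$ there are $k+1$ free stubs of each type, so time runs downward from $k_0=n-s-1$. Let $G$ be the graph built so far.

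Let $\iota:\cN\to\R^{E\times[n]}$ send $f$ to $(f(c))_c$. Let $\Pi_e$ be the orthogonal projection, of rank $k$, onto the vectors of sum zero supported on the free stubs of type $e$. Put $\Pi=\sum_e\Pi_e$, and let $\hat\Pi$ be $\Pi$ plus the coordinate projection onto the ports. Let $f_e$ be the mean of $f$ over the free stubs of type $e$. With $r=\sqrt{(1-\delta)/q}$ and $z=\rho-\delta^2$, define on $\cN$
\begin{equation}\label{eq:P}
P^\sigma(f)=\langle f,(z-\sigma A_G)f\rangle-\sigma(k+1)\sum_ef_ef_{\bar e}-r|\hat\Pi\iota f|^2\qquad(\sigma\in\Sigma).
\end{equation}
When $P^\sigma$ is positive definite, put
\[
\hat S^\sigma=\sigma\hat\Pi\bigl((1-r^2)\,\iota(P^\sigma)^{-1}\iota^T-r\bigr)\hat\Pi,\qquad S^\sigma=\Pi\hat S^\sigma\Pi .
\]
We usually omit the superscript $\sigma$.

A \emph{step} chooses a free stub $a_e$ of each type $e$ and joins $a_e$ to $a_{\bar e}$. Primes denote values after the step. Let $\Xi$ be the matrix with orthonormal columns $\xi_e=\sqrt{(k+1)/k}\;\Pi_e\one_{a_e}$, and let $J$ be the permutation matrix of $e\mapsto\bar e$. Then $\Pi_e'=\Pi_e-\xi_e\xi_e^T$. From $f_e'=f_e-(f(a_e)-f_e)/k$ we get
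\begin{equation}\label{eq:step}
P'(f)=P(f)+\langle\Xi^T\iota f,(r-\sigma J)\,\Xi^T\iota f\rangle .
\end{equation}
The same formula describes joining all the free stubs at once. In that case the columns of $\Xi$ are an orthonormal basis of the range of $\Pi$, the involution $J$ represents the pairing in this basis, $\Pi'=0$, and $P'$ has no middle term.

\begin{lemma}\label{lem:update}
In both cases put $B=\Xi^TS\Xi$ and $Q=I-\Xi\Xi^T$. If $P>0$ and $\|B\|<1$, then $P'>0$ and
\[
\hat S'=Q(\hat S+\hat S\Xi W\Xi^T\hat S)Q,\qquad W=(J-B)^{-1}.
\]
\end{lemma}

\begin{proof}
Put $Z=\iota^T\Xi$, so that $Z^TP^{-1}Z=(r+\sigma B)/(1-r^2)$. Then $P'\ge P-(1-r)ZZ^T>0$, because $(r+\|B\|)/(1+r)<1$. The formula is the Woodbury identity, in which
\[
(r-\sigma J)^{-1}+Z^TP^{-1}Z=-\sigma(J-B)/(1-r^2).\qedhere
\]
\end{proof}

We shall use the identities $W=J+WBJ=J+JBJ+JBWBJ$.

\subsection{The initial state and the model trajectory}
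For signs $\sigma_1,\dots,\sigma_m\in\Sigma$ define the arrays
\[
t_m(e_1,\dots,e_m)=\tr\bigl(\Pi_{e_1}S^{\sigma_1}\cdots\Pi_{e_m}S^{\sigma_m}\bigr).
\]
We measure them in the maximum norm. The $i$-th index has \emph{parity} $\pi_i=\sigma_{i-1}\sigma_i$, where $\sigma_0=\sigma_m$. Each $t_2$ is a symmetric matrix.

Let $\sC_{ef}=1$ if $oe=of$, and $\sC_{ef}=0$ otherwise. At time $k_0$ we have $(k_0+1)f_e^2=O(s/n)|f|^2$ on $\cN$. Hence $P=z-dr+O(s/n)>0$. Since $\iota\iota^T=\sC\otimes(I-\one\one^T/n)$, we obtain in operator norm
\begin{gather*}
\hat S=\sigma\hat\Pi(\sM\otimes I)\hat\Pi+O(s/n),\\
\sM=r(\sC-I)+\mu\sC,\qquad\mu=\frac{(1-r\sqrt q)^2+r\delta^2}{z-dr}\asymp\delta^2 .
\end{gather*}
So the initial arrays, for $m\le4$, are
\begin{equation}\label{eq:init}
t_m^0(e_1,\dots,e_m)=\sigma_1\cdots\sigma_m\,n\,\sM_{e_1e_2}\cdots\sM_{e_me_1}+O(s).
\end{equation}

For $\pi=\pm1$ and $\epsilon=k/k_0$ put
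\[
\sU^\pi_k=\epsilon\bigl(I-\pi(1-\epsilon)r^2(\sC-I)J\bigr)^{-1},\qquad\sV_k^\pi=\pi r^2\,\sU_k^\pi(\sC-I).
\]
The matrix $\sV$ is symmetric, and direct multiplication gives
\begin{equation}\label{eq:model}
\sU_{k-1}=\sU_k+\tfrac1k(\sV_{k-1}J-I)\sU_k .
\end{equation}
The matrix $(\sC-I)J/q$ is doubly stochastic; it is the transposed transition matrix of the non-backtracking walk on $X$. Therefore the absolute row sums of $\sU$ are at most $1$, and those of $\sV$ are at most
\[
v=\frac k{k+k_*},\qquad\text{where }k_*=\frac{k_0\delta}{1-\delta}\sim n^{2/3+12\alpha}.
\]
Also $\sV^+J\one=v\one$. The model for $t_3$ is $t_3^*=(\sU^{\pi_1}\otimes\sU^{\pi_2}\otimes\sU^{\pi_3})t_3^0=O(n)$.

Put
\[
k_1=\lceil n^{2/3+60\alpha}\rceil,\qquad k_2=\lceil n^{2/3+10\alpha}\rceil,\qquad k_3=\lceil n^{1/10}\rceil .
\]
The bias will act in the \emph{window} $k_1<k\le2k_1$, where $\delta/\epsilon\asymp n^{-48\alpha}$. Since $1$ is a simple eigenvalue of the walk, every entry of $\sU^+$ in the window is $1/|E|+O(n^{-48\alpha})$. If $X$ is not bipartite, then $\sU^-=O(\epsilon)$. So in the window
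\begin{equation}\label{eq:window}
t_3^*=O(n^{1-48\alpha})+\begin{cases}\sigma n\tau/|E|&\text{if }\sigma_1=\sigma_2=\sigma_3=\sigma,\\0&\text{otherwise,}\end{cases}
\end{equation}
where $\tau=\tr(\sM^3)/|E|^2$. Here $\tau\asymp1$, because $\tr(\sC-I)^3=|E|q(q-1)>0$.

Let $\theta=\theta_k$ be zero outside the window and constant inside it. The constant is fixed by
\begin{equation}\label{eq:theta}
\sum_k2\tau\theta_k/k^2=\mu ,
\end{equation}
so it has order $\delta^2k_1\asymp n^{84\alpha}$.

\subsection{The random process}
Put $\eta=n^{-100\alpha}$, $\lambda=n^{-3\kappa}$, $h=n^{5\kappa}$, $\psi(x)=x^2+x^p$, and
\[
\beta=\begin{cases}n^{1+\alpha}k^{-3/2}&(k\ge k_2),\\n^{-\alpha}&(k<k_2),\end{cases}\qquad\Lambda=\sqrt{k\beta}.
\]
In the window $\beta\asymp n^{-89\alpha}$. For $k_3\le k\le k_0$ we have
\[
\theta\eta\le n^{-15\alpha},\quad\theta\beta\le n^{-4\alpha},\quad\eta^{-3}k^{-1/2}\le\sqrt\beta,\quad\beta\le2n^{-\alpha}(1-v),
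\]
and for $k\ge k_2$ also
\[
(1+\theta)k^{-1/2}\le\beta\le n^{-14\alpha},\quad\Lambda\ge n^{1/4},\quad\beta^{3/4}\le n^{-2\alpha}(1-v).
\]
We use these inequalities without comment.

For a free stub or port $c$, put $u_c=\Pi\hat S\one_c$ and $h_c=|u_c|^2$.

\begin{definition}
A state is \emph{tame} if, for all choices of signs, $P>0$ and:
\begin{enumerate}
\item[(a)] $\Psi_1:=\sum_{c\text{ free}}\psi(\lambda(h_c-1))\le k/h$.
\item[(b)] $\Psi_2:=\sum_{c\text{ free}}\psi(S_{cc}/\eta)\le h^2/\eta^2$.
\item[(c)] $\sum_{c\text{ port}}h_c\le hv$.
\item[(d)] $\|S\|_4\le\Lambda$ if $k\ge k_2$, and $\|S\|_2\le\Lambda$ if $k<k_2$.
\item[(e)] If $k\ge k_2$, then $|t_1|\le\sqrt k$, $|t_2-k\sV^{\sigma_1\sigma_2}|\le k\beta^{3/4}$ and $|t_3-t_3^*|\le n\beta^{1/3}$.
\end{enumerate}
\end{definition}

Initially $S_{cc}=O(\delta^2)$ and $h_c=O(1)$, and $h_c=1+O(\delta)$ unless the vertex of $c$ carries a port. With \eqref{eq:init}, this shows that the initial state is tame.

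Write $v_e=\tr(\Pi_eS^2)/k$, $\Phi=\tr S^2$ and $\cD=\sum_cS_{cc}^2$. In a tame state $\|S\|\le\|S\|_4\le\Lambda$, and for free $c$
\begin{equation}\label{eq:tame}
\begin{gathered}
h_c\le2n^{4\kappa},\qquad|S\xi_e|^2\le h,\qquad|S_{cc}|\le n^\kappa\eta,\qquad\cD\le h^2,\\
v_e\le\min(1,v+n^{-\alpha}),\qquad1-v_e\le2(1-v).
\end{gathered}
\end{equation}

Fix a tame state. Let $\E_0$ denote expectation when the $a_e$ are independent and uniform. Then $\E_0\xi_e=0$ and $\E_0\xi_e\xi_e^T=\Pi_e/k$. For $e\ne f$ and any type $e_0$ it follows that
\begin{equation}\label{eq:B}
\E_0[B_{ef}^2\mid a_{e_0}]\le h/k,\qquad\E_0B_{ef}^2\le\Phi/k^2,\qquad\E_0B_{ee}^2\le2\cD/k .
\end{equation}

Put $\omega_c=\Xi^Tu_c$ and $g=\lfloor\kappa\log_dn\rfloor$. Call a step \emph{good} if, for all signs, all $e\ne f$ and all free $c$,
\[
|B_{ef}|\le\eta,\qquad|\omega_{c,e}\,\omega_{c,f}|\le\eta,\qquad\operatorname{dist}_{G\cup H}(a_e,a_f)>g .
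\]
Given $a_{e_0}$, the step is bad with probability $\tO(\eta^{-2}/k)$. For the first condition this follows from \eqref{eq:B}, and for the third from counting. For the second, we may assume $f\ne e_0$; averaging over $a_f$ bounds $\sum_c\omega_{c,e}^2\omega_{c,f}^2$ by $|S\xi_e|^2h/k$. A good step has $\|B\|\lesssim\eta$, so it preserves positivity. It creates no circuit of length at most $g$.

We choose the step with density $\varphi$, relative to the uniform law, proportional to
\[
\one_{\text{good}}\cdot(1+\ell),\qquad\ell=-\theta\sum_{\sigma\in\Sigma}\tr(JB^\sigma).
\]
Let $\E$ denote the corresponding expectation, given the present state. We have $\E_0[\ell\mid a_e]=0$ and $\ell\lesssim\theta$, and $\ell=O(\theta\eta)$ on good steps. Hence
\begin{equation}\label{eq:law}
0\le\varphi\le1+n^{-\alpha},\qquad\varphi=1+\ell+\varsigma,\qquad\E_0\bigl[|\varsigma|\bigm|a_e\bigr]\lesssim\eta^{-3}/k .
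\end{equation}
Put $\Theta=\sum_{\sigma,e}\Pi_{\bar e}S^\sigma\Pi_e$, so that $\|\Theta\|_4=O(\Lambda)$. For any fixed matrix $Z$,
\begin{equation}\label{eq:tilt}
\E_0\Bigl[(1+\ell)\sum_e\xi_e^TZ\xi_{\bar e}\Bigr]=-\frac{2\theta}{k^2}\tr(Z\Theta).
\end{equation}

The process stops at time $k_3$ or at the first state that is not tame. We shall show that, with probability $1-o(1)$, each of (a)--(e) holds up to and including the stopping time. We use two elementary facts, whose hypotheses are needed only before stopping.

\smallskip
\noindent(P1) \emph{If $Z\ge0$ and $\E Z'\le(1+O(n^{-\kappa})/k)Z+b/k$, then $Z$ ever exceeds $x$ with probability $O(Z_{\mathrm{initial}}+b\log n)/x$.} This is the maximal inequality for nonnegative supermartingales.

\smallskip
\noindent(P2) \emph{Let $Z$ be an array of bounded size with $\E Z'=\mathsf T_kZ+\tO(\cE_k/k)$, where $\mathsf T_k=I+O(1/k)$ does not increase the maximum norm. Suppose that the entries of $Z'$ have conditional variance $\tO(\cE_k^2/k)$ and that initially $Z\lesssim\cE_{k_0}$. Here $\cE_k$ is deterministic and nonincreasing in $k$, with $\cE_k=O(\cE_{2k})$. Then, with probability $1-o(1)$, $Z\lesssim\cE_k$ at all times.} Indeed, let $M$ be the running sum of the differences $Z'-\E Z'$. Kolmogorov's inequality on each dyadic range gives $M\lesssim\cE_k$. Then $(Z-M)'=\mathsf T_k(Z-M)+\tO(\cE_k/k)$, and we sum over the steps.

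\subsection{Traces}
In this subsection $k\ge k_2$.

\begin{lemma}\label{lem:traces}
In a tame state,
\begin{align*}
\E t_1'-t_1&=\tfrac1k\bigl(\tfrac1kt_2J-I\bigr)t_1-\tfrac{2\theta}{k^2}\bigl(\tr(S\Pi_eS\Theta)\bigr)_e+\tO\bigl((\beta\sqrt k+\eta^{-3})/k\bigr),\\
\E t_2'-t_2&=\tfrac1k\bigl(\tfrac1kt_2Jt_2-2t_2\bigr)+\tO(\Lambda^2/k),\\
\E t_3'-t_3&=\tfrac1k\sum_{i=1}^3\bigl(\tfrac1kt_2J-I\bigr)_{(i)}t_3+\tO(\Lambda^3/k),\\
\E\tr S'^4-\tr S^4&\le\tO(n^{-\alpha}\Lambda^4/k).
\end{align*}
The subscript $(i)$ means action on the $i$-th index, and a matrix $t_2$ acting on that index has signs $\sigma_{i-1},\sigma_i$. The conditional variances of $t_1'$, $t_2'$, $t_3'$ are $\tO(\beta^2)$, $\tO(\Lambda^4/k)$, $\tO(\Lambda^6/k)$ respectively.
\end{lemma}

\begin{proof}
Let $m\le4$. Call a quantity \emph{negligible} if it is within the error stated for this $m$. The following are negligible: $\eta^{-3}\Lambda^{m-1}/k$ and $\sqrt\beta\Lambda^m/k$; for $m\ge2$, also $(1+\theta)k^{-1/2}$ and $\theta\beta\Lambda^m/k$; for $m=4$, also $1$.

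By Lemma \ref{lem:update},
\[
t_m'=\tr\prod_{i=1}^m(\Pi_{e_i}-\xi_{e_i}\xi_{e_i}^T)(S^{\sigma_i}+S^{\sigma_i}\Xi W^{\sigma_i}\Xi^TS^{\sigma_i}).
\]
Write $W=J+K$ and multiply out. A term of $t_m'-t_m$ has $m_1$ factors $-\xi\xi^T$ and $m_2$ factors $S\Xi(\cdot)\Xi^TS$. These cut the trace into $m_1+m_2\ge1$ \emph{brackets} $\xi_e^TZ\xi_f$. Each $Z$ is a product of matrices $S$ and projections that begins and ends with an $S$. Its \emph{degree} is the number of factors $S$.

Call the entries of $K$ and the brackets of degree one \emph{small factors}. They are $\tO(1)$, and by \eqref{eq:B} their $L^2(\E_0)$ norm is $\tO(k^{-1/2})$; entries of $K$ are considered on good steps only. A bracket of degree $j\ge2$ satisfies:
\begin{enumerate}
\item[(i)] It is always $\tO(\Lambda^{j-2})$, because $|S\xi_e|^2\le h$.
\item[(ii)] If $e\ne f$, its $L^2$ norm is at most $\|Z\|_2/k\le\beta\Lambda^{j-2}$.
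\item[(iii)] If $j\ge3$, its $L^2$ norm is at most $\sqrt{h/k}\,\Lambda^{j-1}\lesssim\sqrt\beta\Lambda^{j-2}$.
\end{enumerate}
Let $w$ be the sum of $j-2$ over the brackets of degree $j\ge2$. If there are $m_0$ brackets of degree one, then $m_0\le2m_1$ and
\[
w=m-2m_1-m_2+m_0,\qquad w\le m-1 .
\]
For $m=2,3$, (i) and (iii) bound the $L^2$ norm of every term by $\tO(1+\sqrt\beta\Lambda^{m-1})=\tO(\Lambda^m/\sqrt k)$. For $m=1$ every term has a small factor or a bracket as in (ii). This gives the variances. We turn to the means.

\emph{At least two small factors.} The mean absolute value is $\tO(\Lambda^{m-1}/k)$.

\emph{One small factor and $w\le m-2$.} By (i) and (iii), the mean absolute value is $\tO(\Lambda^{m-1}/k+k^{-1/2})$.

In the remaining cases some polynomial terms are averaged exactly. They are $\tO(\Lambda^{m-1})$, so the contribution of $\varsigma$ is negligible. The function $\ell$ acts as $\theta$ times an extra small factor. By the two bounds above its contribution is negligible too, except in the first case below.

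\emph{$(m_1,m_2)=(0,1)$, with $J$.} Apply \eqref{eq:tilt} with $Z$ of degree $m+1$. For $m=1$ this gives the stated term. For $m\ge2$ it gives $O(\theta\Lambda^{m+2}/k^2)$, which is negligible.

\emph{$(m_1,m_2)=(0,1)$, with $K$.} We may replace $K$ by $JBJ$, since the difference is $O(\|B\|^2)$. The terms $B_{\bar e\bar f}\,\xi_e^TZ\xi_f$ with $e\ne f$ contribute $\tO(\sqrt\beta\Lambda^m/k)$ by (ii). By independence, those with $e=f$ contribute $k^{-2}\sum_et_1(\bar e)\tr(\Pi_eZ)$. For $m=1$ this is $k^{-2}t_2Jt_1$. For $m=2$ it is $O(nk^{-3/2})$ by (e), and for $m\ge3$ it is $O(k^{-3/2}\Lambda^{m+1})$. Both of these are negligible.

\emph{$(m_1,m_2)=(1,0)$.} Each of the $m$ terms has $\E_0$-mean $-t_m/k$.

All remaining terms have no small factor.

\emph{$(m_1,m_2)=(0,2)$.} The term is $\sum_{e,f}(\xi_e^TZ_1\xi_f)(\xi_{\bar f}^TZ_2\xi_{\bar e})$. By (ii), the part $e\ne f$ contributes $O(\beta^2\Lambda^{m-2})$, which is negligible. The part $e=f$ has $\E_0$-mean $k^{-2}\sum_e\tr(\Pi_eZ_1)\tr(\Pi_{\bar e}Z_2)$. For $m=2,3$ these are the stated quadratic terms. For $m=4$, summing over types and including the preceding case gives
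\[
\frac4k\sum_e(v_{\bar e}-1)\tr(\Pi_eS^4)+\frac2{k^2}\sum_e\tr(\Pi_eS^3)\tr(\Pi_{\bar e}S^3)\le O(n^2/k^2),
\]
and $n^2/k^2=n^{-2\alpha}\Lambda^4/k$.

\emph{$(m_1,m_2)=(0,3)$ or $(1,1)$.} Going around the trace, the type is inverted at an odd number of cuts. So some bracket has $e\ne f$, and the contribution is $\tO(\beta\Lambda^{m-3})=\tO(\Lambda^{m-1}/k)$.

Every other term has $m=4$ and $w=0$, and is $\tO(1)$.
\end{proof}

\noindent\textbf{Condition (d) for $k\ge k_2$.} Apply (P1) to $\tr S^4/\Lambda^4$. It starts at $O(n^{-2\alpha})$, and $b=\tO(n^{-\alpha})$.

\medskip
\noindent\textbf{Condition (e).} We apply (P2) with $\mathsf T_k=I+\frac1k\sum_i(\sV^{\pi_i}J-I)_{(i)}$. This does not increase the maximum norm, since $v\le1$.

For $Z=t_2-k\sV$, use Lemma \ref{lem:traces} and \eqref{eq:model}. The quadratic remainder is $ZJZ/k^2=O(\beta^{3/2})$, and initially $Z=O(n\delta^2)$. So we may take $\cE_k=\Lambda^2\le n^{-3\alpha}k\beta^{3/4}$.

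For $Z=t_3-t_3^*$, replacing $t_2/k$ by $\sV$ costs $O(n\beta^{3/4}/k)$, and $t_3^{*\prime}=\mathsf T_kt_3^*+O(n/k^2)$. So we may take $\cE_k=\Lambda^3=n^{1+\alpha}\beta^{1/2}\le n^{1-\alpha}\beta^{1/3}$.

The bias is needed for $t_1$, which starts at $\sigma n\mu\one+O(s)$ with $n\mu\asymp n^{1/3+24\alpha}$. In the window, (e) and \eqref{eq:window} give
\[
\tr(S^\sigma\Pi_eS^\sigma\Theta)=\sum_{\sigma',f}\tr(\Pi_fS^\sigma\Pi_eS^\sigma\Pi_{\bar f}S^{\sigma'})=\sigma n\tau+O(n^{1-29\alpha}).
\]
Put $\mu_k=\mu-\sum_{j>k}2\tau\theta_j/j^2$, which vanishes for $k\le k_1$ by \eqref{eq:theta}. Let $Z=t_1-\sigma n\mu_k\one$. The last error term contributes $O(n^{1/3}/k)$ per step. So does $(\mathsf T_k-I)n\mu_k\one=-(1-v)n\mu_k\one/k$. Replacing $t_2/k$ by $\sV^+$ costs $O(\beta^{3/4}/\sqrt k)$. Hence we may take $\cE_k=\sqrt k\beta^{3/4}+n^{1/3}\le n^{-4\alpha}\sqrt k$. Since $n\mu=o(\sqrt{k_1})$, we get $|t_1|\le\sqrt k$ throughout.

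\subsection{Rows and diagonal entries}
From now on $k_3<k\le k_0$. For a port, or a stub that remains free, put $\nu_c=-J\Xi^T\one_c$. This vector does not depend on the step: it is $0$ for a port, and $\one_{\bar e}/\sqrt{k(k+1)}$ for a free stub of type $e$. Lemma \ref{lem:update} and $I+WB=WJ$ give
\begin{equation}\label{eq:entries}
\begin{aligned}
u_c'&=Q\bigl(u_c+S\Xi W(\omega_c+\nu_c)\bigr),\\
\hat S'_{c_1c_2}&=\hat S_{c_1c_2}+(\omega_{c_1}+\nu_{c_1})^TW(\omega_{c_2}+\nu_{c_2})-\nu_{c_1}^TJ\nu_{c_2} .
\end{aligned}
\end{equation}
The last term vanishes for ports and for $c_1=c_2$. The matrix $r\Pi+\sigma S$ is positive semidefinite. Cauchy--Schwarz for this matrix gives $|\omega_c|\le r+o(1)$ for free $c$ on a good step. Thus
\begin{equation}\label{eq:half}
|\omega_c|^2\le0.51 .
\end{equation}

\begin{lemma}\label{lem:row}
In a tame state, fix $u$ in the range of $\Pi$ and $\nu\in\R^E$, with $|u|\le L$ and $|\nu|\le L/k$. Put $\omega=\Xi^Tu$, $y=W(\omega+\nu)$ and $u'=Q(u+S\Xi y)$. Then
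\[
\E|u'|^2=|u|^2+\frac1k\sum_e(v_{\bar e}-1)|\Pi_eu|^2+\tO\Bigl(\frac{\sqrt\beta L^2}k+\frac{\theta\Lambda L|Su|}{k^2}\Bigr).
\]
In particular, if $\nu=0$ then
\begin{equation}\label{eq:decay}
\E|u'|^2\le\bigl(1+(v-1+n^{-\alpha/3})/k\bigr)|u|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Put $\zeta=\Xi^TSu$, $\Gamma=\Xi^TS^2\Xi$ and $\vartheta=|BJ\omega|+|\nu|$. We have $\Xi^T(u+S\Xi y)=Jy-\nu$ and $|y-J\omega|\le2\vartheta$. Therefore
\begin{equation}\label{eq:row}
\begin{aligned}
|u'|^2-|u|^2&=2\zeta^Ty+y^T\Gamma y-|Jy-\nu|^2\\
&=\sum_e\omega_e^2(\Gamma_{\bar e\bar e}-1)+2\zeta^TJ\omega+R,\\
R&\lesssim\sum_{e\ne f}|\omega_e\omega_f\Gamma_{\bar e\bar f}|+(|\zeta|+|\omega|+\vartheta)\vartheta .
\end{aligned}
\end{equation}
Now $BJ\omega=\sum_e\omega_eB\one_{\bar e}$, and $\E_0[|B\one_{\bar e}|^2\mid a_e]\lesssim1/k$ by \eqref{eq:B}. So
\begin{equation}\label{eq:moments}
\E_0|\omega|^2=|u|^2/k,\qquad\E_0|\zeta|^2\le\beta|u|^2,\qquad\E_0|BJ\omega|^2\lesssim|u|^2/k^2 .
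\end{equation}
Also $\E_0\Gamma_{ef}^2\le\beta^2$ for $e\ne f$. Hence $\E|R|\lesssim\sqrt\beta L^2/k$.

Under $\E_0$, the two main terms in \eqref{eq:row} give the stated sum. For the first, passing to $\E$ costs $\tO((\theta k^{-1/2}+\eta^{-3}/k)L^2/k)$, by conditioning on $a_e$. For the second, $\ell$ contributes $O(\theta\Lambda L|Su|/k^2)$ by \eqref{eq:tilt}, and $\varsigma$ contributes $\tO(\eta^{-3}L^2k^{-3/2})$ because $|\zeta|\lesssim L$.
\end{proof}

\noindent\textbf{Condition (c).} We have $v'/v=1+(v-1)/k+O(k^{-2})$. By \eqref{eq:decay}, (P1) applies with $b=0$ to $v^{-1}\sum_{c\text{ port}}h_c$. This starts at $O(s)=o(h)$.

\medskip
Conditions (a) and (b) rest on one lemma. By convention, a quantity attached to a stub is left unchanged when that stub is chosen. We write $\dot\psi$ for the derivative of $\psi$.

\begin{lemma}\label{lem:potential}
In a tame state, let numbers $x_c$ be attached to the free stubs, with $\Psi=\sum_c\psi(x_c)\le k/h$. Suppose that $x_c'=x_c+\sum_e\omega_{c,e}^2x_{a_{\bar e}}+\varrho_c$ when $c$ remains free, and put $\varrho_c=0$ otherwise. Then the sum $\Psi'$ over the stubs that remain free satisfies
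\begin{multline*}
\E\Psi'\le\Bigl(1+\frac{-1+\frac23v+O(n^{-\kappa})}k\Bigr)\Psi+\sum_c\dot\psi(x_c)\,\E(x_c'-x_c)\\
+O\Bigl(\sum_c\E\bigl[\psi(\varrho_c)+\psi(x_c)\varrho_c^2\bigr]\Bigr).
\end{multline*}
\end{lemma}

\begin{proof}
By \eqref{eq:law}, removing the chosen stubs subtracts $(1+O(n^{-\kappa}))\Psi/k$ on average. For the other stubs use
\begin{align*}
\psi(x+y)&\le\psi(x)+\dot\psi(x)y+1.1\,\psi(y)+O(\psi(x)y^2),\\
\psi(y+\varrho)&\le1.1\,\psi(y)+O(\psi(\varrho)).
\end{align*}
Put $y_c=\sum_e\omega_{c,e}^2x_{a_{\bar e}}$. Convexity and \eqref{eq:half} give $\psi(y_c)\le0.51\sum_e\omega_{c,e}^2\psi(x_{a_{\bar e}})$. We have $\E_0\sum_c\omega_{c,e}^2=v_e$, and $a_e$ is independent of $a_{\bar e}$ under $\E_0$. Hence $1.21\sum_c\E\psi(y_c)\le\frac23(v+n^{-\alpha})\Psi/k$. In the same way $\E y_c^2\le h_c\Psi/k^2=O(n^{-\kappa}/k)$.
\end{proof}

\noindent\textbf{Condition (a).} Take $x_c=\lambda(h_c-1)$. The stub $c$ is chosen with probability $O(1/k)$. Given that $a_f=c$, we have $|\omega_{c,f}|\le2|S_{cc}|$, and the main terms in \eqref{eq:row} have mean absolute value $\tO(S_{cc}^2+\sqrt\beta)$. So Lemma \ref{lem:row} gives
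\[
\E(h_c'-h_c)=\frac1k\sum_e(v_{\bar e}-1)|\Pi_eu_c|^2+b_c,\qquad b_c\lesssim\frac{\sqrt\beta+S_{cc}^2}k+\frac{\theta\Lambda|Su_c|}{k^2}.
\]
The sum over $e$ is nonpositive. It makes a positive contribution in Lemma \ref{lem:potential} only when $-\lambda\le x_c<0$, and by \eqref{eq:tame} these contributions total $O(\lambda^2(1-v))$.

Next, $\max_c|b_c|\le n^{-\alpha/3}/k$. Since $\sum_c|Su_c|^2\le\Lambda^4$, we also have $\sum_cb_c^2\lesssim\beta/k$. Using $|\dot\psi(x)|\le2|x|+p\psi(x)$, we get
\[
\sum_c|\dot\psi(x_c)b_c|\le O(n^{-\kappa})\Psi_1/k+\tO(\beta).
\]

For the remainder, \eqref{eq:row} gives
\[
\varrho_c\lesssim\frac1k+\sum_e|\omega_{c,e}|\Bigl(|\zeta_{c,\bar e}|+\sum_{f\ne e}|\omega_{c,f}|+|B\one_{\bar e}|\Bigr),\qquad\zeta_c=\Xi^TSu_c .
\]
Hence $\E\varrho_c^2\lesssim\beta/k$. Moreover $\E_0[\one_{\text{good}}\sum_c\varrho_c^2\mid a_{e_0}]\lesssim\beta+\eta^2$ for each $e_0$. To see this, use $\|B\|\lesssim\eta$ in the last product. In the other products, average a factor whose type is not $e_0$. Then sum over $c$, using $\sum_c\omega_{c,e}^2\le h$ and $\sum_c\zeta_{c,e}^2\le h\Lambda^2$.

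By \eqref{eq:entries} and \eqref{eq:half}, $h_c'=O(h_c+\sum_eh_{a_e})$. Therefore
\[
\varrho_c^{p-2}=O\Bigl(1+\psi(x_c)+\sum_e\psi(x_{a_e})\Bigr),
\]
and the last term of Lemma \ref{lem:potential} is $\tO(\beta+(\beta+\eta^2)\Psi_1/k)$. Altogether
\[
\E\Psi_1'\le\Bigl(1+\frac{-1+\frac23v+O(n^{-\kappa})}k\Bigr)\Psi_1+O(\lambda^2(1-v)).
\]
In one step $k(1-v)^{2/3}$ is multiplied by $1+(-1+\frac23v)/k+O(k^{-2})$. So (P1) applies to $\Psi_1/(k(1-v)^{2/3})$, with initial value and $b$ both $O(\lambda^2)$. Thus (a) fails with probability $O(h\lambda^2\log n)=o(1)$.

\medskip
\noindent\textbf{Condition (b).} Take $x_c=S_{cc}/\eta$, and write $\omega=\omega_c$ and $L_c=\sqrt{h_c}+k^{-1/2}$. If $c$ remains free, then by \eqref{eq:entries}
\[
S_{cc}'-S_{cc}=\omega^TJ\omega+\sum_{e,f}\omega_e\omega_fB_{\bar e\bar f}+O\bigl(|BJ\omega|^2+|\omega|/k+k^{-2}\bigr).
\]
On good steps this gives $\varrho_c=O(1)$. With \eqref{eq:moments} it gives $\E\varrho_c^2=O(\eta^{-2}hL_c^2/k^2)$. The mean increment is
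\[
b_c:=\E(S_{cc}'-S_{cc})=\frac1{k^2}\sum_e|\Pi_eu_c|^2t_1(\bar e)-\frac{2\theta}{k^2}u_c^T\Theta u_c+O(\sqrt h\,L_ck^{-3/2}).
\]
Indeed, the terms $\omega_e\omega_fB_{\bar e\bar f}$ with $e\ne f$ contribute $O(h_c\sqrt\Phi/k^2)$, where $\Phi=O(k)$. The other effects of the change of measure are $\tO(h_c\eta^{-3}/k^2)$. The remainder above, and the event that $c$ is chosen, each contribute $O(L_ck^{-3/2})$.

We have $\sum_cL_c^2=O(\Phi+1)$ and $\sum_c(u_c^T\Theta u_c)^2\le h\|\Theta S\|_2^2=O(h\Lambda^4)$. For $k\ge k_2$ use $|t_1|\le\sqrt k$. For $k<k_2$ use $|t_1|\le\sqrt{2k\cD}$ and $\Phi\le kn^{-\alpha}$. This yields
\[
k\sum_cb_c^2+\eta^2\sum_c\E\varrho_c^2\le\frac{b_*}k,\qquad b_*=\begin{cases}O(h)&(k\ge k_2),\\\tO(n^{-\alpha})&(k<k_2).\end{cases}
\]
Also $|b_c|/\eta$ and $\E\varrho_c^2$ are $o(1/k)$, uniformly in $c$. Since $2|x_cb_c|/\eta\le x_c^2/(10k)+10kb_c^2/\eta^2$, Lemma \ref{lem:potential} gives
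\begin{equation}\label{eq:diag}
\E\,\eta^2\Psi_2'\le\Bigl(1-\frac1{5k}\Bigr)\eta^2\Psi_2+O(b_*/k).
\end{equation}
Initially $\Psi_2\le1$. By (P1), (b) fails with probability $O(h^{-1}\log n)$.

\subsection{The last edges}
\textbf{Condition (d) for $k<k_2$.} Let $k\le k_2$, so that $v=o(1)$. With $\tilde S=S+S\Xi W\Xi^TS$ we have
\[
\Phi'=\|Q\tilde S\|_2^2-\|QS\Xi WJ\|_2^2 .
\]
By \eqref{eq:decay}, applied to each column, the first term has mean at most $(1-(1-o(1))/k)\Phi$. The second equals $(1+o(1))(\|S\Xi\|_2^2-\|B\|_2^2)$, and $\E\|S\Xi\|_2^2=(1+o(1))\Phi/k$. Hence, by \eqref{eq:B},
\begin{equation}\label{eq:frob}
\E\Phi'\le\Bigl(1-\frac3{2k}\Bigr)\Phi+O(\cD/k).
\end{equation}
At time $k_2$, (e) gives $\Phi/k=O(n^{-2\alpha})$. So (P1), applied to $\Phi/k$ with $b=O(h^2/k_3)$, shows that (d) persists.

\medskip
We have proved that with probability $1-o(1)$ the process reaches time $k_3$ in a tame state. We need two more properties of that state.

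First, $\|S\|\le1/2$ with probability $1-o(1)$. Count all quantities as zero once tameness has failed. For $k\le k_2$, \eqref{eq:diag} shows that the unconditional mean of $\cD\le\eta^2\Psi_2$ is $\tO((k/k_2)^{1/5}+n^{-\alpha})$. By \eqref{eq:frob} the mean of $\Phi$ is then
\[
\tO\bigl(k_2(k/k_2)^{3/2}+(k/k_2)^{1/5}+n^{-\alpha}\bigr),
\]
which is $o(1)$ at $k=k_3$.

Second, the block of $\hat S$ indexed by the ports has norm $o(\delta)$ with probability $1-o(1)$. It starts at $O(\delta^2)$, because the ports are at distinct vertices. In one step an entry changes by
\[
\omega_{c_1}^TJ\omega_{c_2}+\omega_{c_1}^TWBJ\omega_{c_2}.
\]
By (c), \eqref{eq:law}, \eqref{eq:tilt} and \eqref{eq:moments}, this has mean $\tO(vk^{-3/2}+\theta\Lambda/k^2)$ and second moment $\tO(v^2/k^2)$. Now
\[
\sum_kvk^{-3/2}=O(k_*^{-1/2}),\qquad\sum_k\frac{v^2}{k^2}=O(k_*^{-1}),\qquad\sum_k\frac{\theta\Lambda}{k^2}=O(\delta n^{-2\alpha}),
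\]
and $k_*^{-1/2}=O(\delta n^{-18\alpha})$. There are $O(s^2)$ entries, so Chebyshev's inequality proves the claim.

Fix an outcome with both properties, and join the remaining free stubs in any way that respects types. By Lemma \ref{lem:update}, $P$ stays positive definite. The port block changes by at most $2\sum_{c\text{ port}}h_c\le2hk_3/k_*=o(\delta)$. So the port block of $\iota P^{-1}\iota^T$ has norm $(r+o(\delta))/(1-r^2)$, and therefore
\[
\langle f,(z-\sigma A_G)f\rangle-r\sum_{c\text{ port}}f(c)^2=P(f)\ge\Bigl(\frac1r-r-o(\delta)\Bigr)\sum_{c\text{ port}}f(c)^2 .
\]
Since $1/r\ge\sqrt q(1+\delta/2)$, this is part (1) of Proposition \ref{prop}.

For part (2) we use a standard switching argument. Count the circuits of lengths $1,2,\dots,g$ that contain an edge of the last pairing, and choose the pairing to minimize this list lexicographically. Suppose that the shortest such circuit has length $j\le g$ and contains the edge $xy$ of the pairing. Among the $k_3+1$ edges of the pairing over the same edge of $X$, there is an edge $x'y'$ at distance more than $g$ from $xy$. Replace the two by $xy'$ and $x'y$. A new circuit of length at most $g$ must contain both new edges and an old path from $x$ to $y$. That path has length at least $j-1$, so the circuit is longer than $j$. The list has decreased, a contradiction. This proves Proposition \ref{prop}. \qed

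\section{Examples}

If $F$ is $(m+1)$-regular, the least eigenvalue of $\Delta_F$ is $(\sqrt q-m)(1-q^{-1/2})$. So $F$ is admissible exactly when $m\le\sqrt q$. Thus every circuit is admissible, and the largest clique that occurs in arbitrarily large $d$-regular Ramanujan graphs has $\lfloor\sqrt q\rfloor+2$ vertices. The graph $K_4$ in degree $5$, and a vertex with two loops in degree $10$, are non-bipartite examples with $\Delta_F$ singular. In both cases $F^*$ is the minimal common covering of a Ramanujan tower.

\begin{lemma}\label{lem:handle}
The condition $\Delta_F>0$ is preserved by attaching a pendant edge to a stub, and by joining two stubs by a sufficiently long path.
\end{lemma}

\begin{proof}
Take the Schur complement onto $VF$. For a pendant edge it is exactly $\Delta_F$. For a path, the block of interior vertices is $\sqrt q+q^{-1/2}-A_{\text{path}}>0$. As the length grows, the two diagonal corner entries of its inverse tend to $q^{-1/2}$, and the other two tend to $0$. So the Schur complement tends to $\Delta_F$.
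\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(1) In Theorem \ref{thm:main}, take $Y$ to be the tree and $F$ a circuit of length $g$. Discard the first few graphs of the tower.

(2) Lemma \ref{lem:handle} gives connected admissible graphs $F$ of every finite rank, and Theorem \ref{thm:main} applies to $Y=F^*$.

For infinite rank, let $F_1$ be a vertex of a non-bipartite Ramanujan graph $X_1$. Suppose that $F_j\subset X_j$ and $\Delta_{F_j}>0$. Attach pendant edges to all stubs of $F_j$, and then join two of the new stubs by a long path, keeping $\Delta>0$. Call the result $F_{j+1}$. By irreducibility, $X_j$ has arbitrarily long non-backtracking paths with prescribed first and last edges. So the length can be chosen to make the inclusion of $F_j$ extend to an immersion $F_{j+1}\to X_j$. Theorem \ref{thm:cover} gives $X_{j+1}\supset F_{j+1}$. The union of the $F_j$ is $d$-regular, has infinite rank and covers every $X_j$. It is the minimal common covering, as in the proof of Theorem \ref{thm:main}.

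(3) If $Y$ is Ramanujan, apply Lemma \ref{lem:first} to its balls. Conversely, every finite subgraph $F$ of a rooted limit $Y$ is admissible by Lemma \ref{lem:adm}(3). So $\|A_F\|\le\rho$ for all such $F$, and $\|A_Y\|\le\rho$.
\end{proof}

\section{Remarks and open questions}\label{sec:remarks}

\begin{itemize}
\item Corollary \ref{cor}(3) needs no assumption on the fundamental group, but Theorem \ref{thm:main} does.

\begin{lemma}
For $q\ge5$ there is an infinite Ramanujan graph that covers only finitely many finite Ramanujan graphs.
\end{lemma}

\begin{proof}
To every vertex of the $q$-regular tree $Z$ attach a path of length $j$ ending in a loop. Call this infinite graph $F$, and let $Y=F^*$. Eliminating the paths from $\Delta_F$ leaves $\rho-\gamma_j-A_Z$, where
\[
\gamma_1=(\sqrt q+2q^{-1/2}-2)^{-1},\qquad\gamma_{i+1}=(\sqrt q+q^{-1/2}-\gamma_i)^{-1}.
\]
Since $0<\gamma_1<\sqrt q$, all $\gamma_i$ are positive and $\gamma_i\to q^{-1/2}$. Also $\rho-\|A_Z\|=2\sqrt q-2\sqrt{q-1}>q^{-1/2}$. So for large $j$ the graph $Y$ is Ramanujan, by \eqref{eq:tree}.

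Suppose that $Y$ covers a finite Ramanujan graph $X$, and let $U$ be the image of $VZ$. The subgraph induced on $U$ has all degrees at least $q$. Hence $q|U|\le\rho|U|+d|U|^2/|VX|$. As $q>\rho$, a fixed positive proportion of the vertices of $X$ are within distance $j$ of a loop. But by \cite[Theorem 2]{AGV}, the proportion of vertices of a $d$-regular Ramanujan graph whose neighbourhood of a given radius is a tree tends to $1$ as the graph grows.
\end{proof}

\begin{question}
Which infinite Ramanujan graphs with infinitely generated fundamental group are minimal common coverings of Ramanujan towers?
\end{question}

\item Our towers are not explicit, and we have not tried to optimize $c_0$. Theorem \ref{thm:cover}, applied to a one-vertex graph of even degree, gives Ramanujan graphs with $N$ vertices and $\lfloor N^{c_0}\rfloor$ loops. By \cite{AGV} the number of loops is always $o(N)$.

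\begin{question}
In a fixed degree, can a Ramanujan graph with $N$ vertices have $N^{1-o(1)}$ loops?
\end{question}
\end{itemize}

\end{document}
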